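\documentclass[12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\addtokomafont{section}{\rmfamily}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\rmfamily Hermitian geometries with closed torsion in dimension six}
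\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider compact complex threefolds carrying a Hermitian connection with skew-symmetric and closed torsion, which is not assumed to be parallel. We extend to them the theorem that a compact complex surface is K\"ahler exactly when its first Betti number is even: such a threefold is K\"ahler if and only if $b_1=2h^{1,0}_A$. The non-K\"ahler ones fall into three cohomological types, and each of them carries a nonzero closed positive $(1,1)$-current with trivial Aeppli class. If the first Bott--Chern class vanishes, the threefold is projective or has a nonzero holomorphic vector field.
\end{abstract}

\section{Introduction}

A \emph{Hermitian geometry with closed torsion} is a Hermitian manifold $(X,\omega)$ whose Bismut connection, the unique Hermitian connection with skew-symmetric torsion, has a closed torsion form. This amounts to $\pa\pb\omega=0$, and $\omega$ is then called \emph{pluriclosed}, or SKT. These metrics are the setting of the pluriclosed flow \cite{ST}, and they include those with closed torsion and holonomy in $\mathrm{SU}(n)$ \cite{GFJS,ALL}.

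When the torsion is also parallel, one obtains the Hermitian members of the class of PSCT geometries of Moroianu--Schwahn \cite{MS}. They are locally products of a K\"ahler manifold, a Lie group and three-dimensional Sasaki manifolds, see Barbaro--Pediconi--Tardini \cite{BPT} and \cite[Thm.~C]{MS}. In these models the non-K\"ahler behaviour is visible on one-forms. For instance, the contact form of a Sasaki factor is not closed, and its differential is a semipositive $(1,1)$-form.

Without parallelism there is no local classification, but for compact complex surfaces, all of which are pluriclosed \cite{Ga}, this feature persists. A surface is K\"ahler if and only if $b_1$ is even, and otherwise it carries a nonzero exact positive $(1,1)$-current. The first statement is Kodaira's conjecture, and we refer to Buchdahl \cite{Bu} and Lamari \cite{La} for proofs that do not use the classification of surfaces. To formulate it in higher dimension we use the following numbers.

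\begin{defn}
For a compact connected complex manifold $X$, let $h^{1,0}_A$ be the dimension of the Aeppli cohomology group
\[H^{1,0}_A:=\{\nu\in\Omega^{1,0}\mid\pa\pb\nu=0\}/\pa\Omega^{0,0},\]
and let $k$ be the dimension of the space of $\pa$-exact holomorphic two-forms.
\end{defn}

One has $h^{1,0}_A=h^{0,1}+k$. On a surface $k=0$, and $b_1$ is even if and only if $b_1=2h_A^{1,0}$.

In higher dimension, pluriclosed manifolds are known to be K\"ahler under various additional assumptions. Chiose \cite{Ch1} treated manifolds bimeromorphic to K\"ahler ones, and Verbitsky \cite{Ve} twistor spaces. Recent work deals with quotients of homogeneous spaces that are balanced \cite{Kw} or Hermitian-symplectic \cite{CC}, and with balanced manifolds carrying a Hermitian connection with parallel torsion \cite{CZ}. Closest to our results are two statements valid on every pluriclosed threefold. Chiose--R\u asdeaconu \cite{CR} showed that $h^{1,0}\le h^{1,0}_A\le h^{1,0}+1$, and Chiose \cite{Ch2} showed that a nef class of positive self-intersection forces the threefold to be K\"ahler.

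We now state our results. In all of them, $X$ is a compact connected complex threefold admitting a pluriclosed metric. The first is the three-dimensional form of Kodaira's conjecture.

\medskip\noindent
\textbf{Theorem A.} (Theorem~\ref{thm:crit} below)
{\em $X$ is K\"ahler if and only if $b_1=2h^{1,0}_A$. Equivalently, $X$ is K\"ahler if and only if every $\pa\pb$-closed $(1,0)$-form is the sum of a holomorphic form and a $\pa$-exact form.}

\medskip
The torsion is a three-form, but the criterion involves only one-forms and makes no assumption on the torsion class. Our second result extends Lamari's theorem and describes the non-K\"ahler case.

\medskip\noindent
\textbf{Theorem B.} (Theorems~\ref{thm:current} and~\ref{thm:types} below)
{\em If $X$ is not K\"ahler, it carries a nonzero closed positive $(1,1)$-current $T$ and a holomorphic two-form $\sigma$ such that $T+\sigma+\bar\sigma$ is exact. Moreover, exactly one of the following holds:
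\begin{enumerate}[\upshape(I)]
\item $b_1=2h^{1,0}+1$, $h^{0,1}=h^{1,0}+1$, $k=0$, and $T$ is exact;
\item $b_1=2h^{1,0}$, $h^{0,1}=h^{1,0}+1$, $k=0$, and $T$ is exact;
\item $b_1=2h^{1,0}$, $h^{0,1}=h^{1,0}$ and $k=1$.
\end{enumerate}
All three types occur.}

\medskip
The current $T$ excludes balanced and Hermitian-symplectic metrics, so the three-dimensional cases of the questions of Fino--Vezzoni \cite{FV} and Streets--Tian \cite{ST} follow along the way. The point of Theorem~B is that $T$ is \emph{closed}. From the absence of balanced metrics, duality \cite{Mi} would only produce a $\pa\pb$-closed current.

We also obtain projectivity criteria (Corollary~\ref{cor:proj}), and the following dichotomy for Calabi--Yau threefolds that are not assumed to be K\"ahler.

\medskip\noindent
\textbf{Theorem C.} (Theorem~\ref{thm:cy} below)
{\em If the first Bott--Chern class of $X$ vanishes, then either $X$ carries a nonzero holomorphic vector field, or $X$ is projective with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$.}

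\medskip
The proofs have a linear and a nonlinear part. In Section~\ref{sec:index} we compute the index of a first-order operator in two ways. This operator is an explicit version of a Dirac operator occurring in the work of Bismut \cite{Bi} and in Cavalcanti's Hodge theory of pluriclosed manifolds \cite{Ca}. The comparison produces a distinguished closed $(1,1)$-form. In Section~\ref{sec:pos} we prove the positivity theorem that applies to this form. Its strategy is modelled on \cite{Bu}, and its last step uses an inequality from Chiose \cite{Ch2} and Popovici \cite{Po}. The new ingredient is a way of deforming pluriclosed metrics past the subvarieties along which positivity breaks down. Both parts use that the dimension is three, and we do not know whether Theorems A and B hold in higher dimension.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $X$ is a compact connected complex threefold, and a \emph{metric} is a positive definite $(1,1)$-form. Forms are smooth. We write $H^{p,q}$ for Dolbeault cohomology, so that $H^{p,0}$ is the space of holomorphic $p$-forms. For $\alpha\in\Omega^{1,0}$ we put
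\[D\alpha:=\pb\alpha+\pa\bar\alpha,\]
which is the $(1,1)$-part of $d(\alpha+\bar\alpha)$. For real functions $\varphi$ we have $\ddb\varphi=D(-\frac i2\pa\varphi)$. If $\omega_0$ is pluriclosed, $\A(\omega_0)$ denotes the convex set of all metrics of the form $\omega_0+D\alpha$. They are again pluriclosed.

Let $\omega$ be a metric, and let $\sigma\in\Omega^{2,0}$, $a\in\Omega^{1,1}$ and $\psi\in\Omega^{2,1}$, with $a$ and $\psi$ \emph{primitive}, that is, $a\wedge\omega^2=0$ and $\psi\wedge\omega=0$. By the pointwise Hodge--Riemann relations,
\begin{equation}\label{HR}
\|\sigma\|^2:=\int\sigma\wedge\bar\sigma\wedge\omega,\qquad
\|a\|^2:=-\int a\wedge\bar a\wedge\omega,\qquad
\|\psi\|^2:=-\int i\psi\wedge\bar\psi
\end{equation}
are positive definite.

A \emph{Gauduchon form} is a positive definite $(2,2)$-form $S$ with $\pa\pb S=0$. By \cite{Ga}, there is a unique positive function $m$ such that $m\omega^2$ is Gauduchon and $\int m\omega^3=1$. The \emph{degree} of a $(1,1)$-form $\gamma$ is
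\[\deg_\omega\gamma:=\int\gamma\wedge m\omega^2.\]
It depends continuously on $\omega$ and vanishes on $\pa\pb$-exact forms, and $\deg_\omega\omega=1$. By the Fredholm alternative there is a function $\chi$ such that $\gamma+\ddb\chi-(\deg_\omega\gamma)\omega$ is primitive.

The metric $\omega$ is \emph{Hermitian-symplectic} if $\Omega=\omega+\beta+\bar\beta$ is closed for some $\beta\in\Omega^{2,0}$. This means that $\pa\beta=0$ and $\pa\omega+\pb\beta=0$. In this case
\begin{equation}\label{HS}
\int\Omega^3=\int\omega^3+6\|\beta\|^2,\qquad(\Omega^2)^{2,2}=\omega^2+2\beta\wedge\bar\beta,
\end{equation}
and the latter form is Gauduchon, since $\Omega^2$ is closed.

\begin{defn}
Fix a metric $\omega_0$. A real $(1,1)$-form $\theta$, not necessarily closed, is \emph{big} if there is $\delta>0$ with $\int\theta\wedge S\geq\delta\int\omega_0\wedge S$ for all Gauduchon forms $S$.
\end{defn}

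Bigness is an open and convex condition. We collect the analytic results on which we rely.

\begin{thm}\label{thm:known}
Let $\omega_0$ be a metric and $\theta$ a real $(1,1)$-form on $X$.
\begin{enumerate}[\upshape(i)]
\item {\upshape(Tosatti--Weinkove \cite{TW})} For every positive volume form $F$ there are a unique $c\in\R$ and a unique metric $\omega=\omega_0+\ddb\varphi$ with $\omega^3=e^cF$.
\item {\upshape(Lamari \cite[Lemme~3.3]{La})} If $\int\theta\wedge S\geq0$ for all Gauduchon forms $S$, then $\theta+\ddb u$ is a positive current for some real distribution $u$.
\item {\upshape(Part (ii) and Demailly's regularization \cite{De})} If $\theta$ is big, there are $\delta>0$ and a continuous function $u:X\to[-\infty,0]$ such that $Z:=\{u=-\infty\}$ is a proper analytic subset, possibly empty, and on $X\setminus Z$ the function $u$ is smooth with $\theta+\ddb u\geq\delta\omega_0$.
\item {\upshape(Angella--Guedj--Lu \cite[Thm.~B]{AGL})} If $\omega_0$ is pluriclosed, there are constants $v_\pm>0$ with $v_-\le\int\omega^3\le v_+$ for all metrics $\omega=\omega_0+\ddb\varphi$.
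\item {\upshape(Part (ii), Demailly--P\u aun \cite[Thm.~3.4]{DP} and Chiose \cite[Thm.~2.2]{Ch1})} If $\omega_0$ is pluriclosed and $\theta$ is closed and big, then $X$ is K\"ahler.
\end{enumerate}
\end{thm}

From now on $\omega$ is pluriclosed. For closed $(1,1)$-forms $a,a'$ we set
\[q(a,a'):=\int a\wedge a'\wedge\omega.\]
By Stokes' theorem, $q$ is unchanged when $\omega$ varies in $\A(\omega)$, and when $\pa\pb$-exact forms are added to $a$ or $a'$. Writing $a+\ddb\chi=(\deg_\omega a)\omega+a_0$ with $a_0$ primitive, we obtain the familiar Hodge index formula
\begin{equation}\label{HI}
q(a,\bar a)=|\deg_\omega a|^2\int\omega^3-\|a_0\|^2.
\end{equation}
In particular, if $q(a,\bar a)\geq0$ and $\deg_\omega a=0$, then $a$ is $\pa\pb$-exact.

For $\nu\in\Omega^{1,0}$ we have
\[\pa\pb(\nu\wedge\bar\nu)=2\Re(\nu\wedge\pa\pb\bar\nu)+\pb\nu\wedge\pa\bar\nu-\pa\nu\wedge\pb\bar\nu.\]
Integrating against $\omega$ gives
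\begin{equation}\label{basic}
\|\pa\nu\|^2-\int\pb\nu\wedge\overline{\pb\nu}\wedge\omega
=2\Re\int\omega\wedge\nu\wedge\pa\pb\bar\nu
=2\Re\int\pa(\omega\wedge\nu)\wedge\pb\bar\nu.
\end{equation}

A holomorphic form $\pa\chi$ vanishes by the maximum principle, so $H^{1,0}$ embeds into $H_A^{1,0}$. We put
\[N:=H^{1,0}_A/H^{1,0}.\]
A $\pa\pb$-closed form $\nu$ is zero in $N$ if and only if the closed form $\pb\nu$ is $\pa\pb$-exact. The next lemma is essentially known, cf.~\cite{JY,CR}.

\begin{lem}\label{lem:N}
Let $X$ admit a pluriclosed metric.
\begin{enumerate}[\upshape(i)]
\item Holomorphic one-forms and two-forms are closed.
\item If $\pa\pb\nu=0$ and $a=\pb\nu$, then $q(a,\bar a)=\|\pa\nu\|^2$.
\item $\dim N=(h^{0,1}-h^{1,0})+k\le1$, and $2h^{1,0}\le b_1\le h^{1,0}+h^{0,1}$.
\item $N=0$ if and only if $b_1=2h^{1,0}_A$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (ii) is a special case of \eqref{basic}, and it implies (i) for one-forms. If $\sigma\in H^{2,0}$, then $d\sigma$ has type $(3,0)$ and $\int d\sigma\wedge d\bar\sigma=0$, so $d\sigma=0$.

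The map $\nu\mapsto\pa\nu$ sends $H^{1,0}_A$ onto the space of $\pa$-exact holomorphic two-forms, with kernel $\overline{H^{0,1}}$. Thus $h^{1,0}_A=h^{0,1}+k$. By (ii) and \eqref{HI}, the functional $\nu\mapsto\deg_\omega\pb\nu$ is injective on $N$. By (i) and the maximum principle, $H^{1,0}\oplus\overline{H^{1,0}}$ embeds into $H^1(X,\C)$. The upper bound on $b_1$ is Fr\"olicher's inequality. This proves (iii), and (iv) follows from $2h^{1,0}\le b_1\le h^{1,0}+h^{1,0}_A$.
\end{proof}

The following examples will realize the three types in Theorem~B. The first two are PSCT geometries.

\begin{ex}\label{ex1}
The product of a standard Hopf surface with a compact curve is pluriclosed and has odd $b_1$. The space $N$ is spanned by $\pa\log|z|^2$.
\end{ex}

\begin{ex}\label{ex2}
The standard Calabi--Eckmann structure on $S^3\times S^3$, with the product of the unit metrics, is pluriclosed and has $b_1=0$. If $\xi_1,\xi_2$ are the contact forms, then $\nu=\xi_1+i\xi_2$ has type $(1,0)$ and $d\nu$ has type $(1,1)$. Since $X$ is not K\"ahler along the fibres of the double Hopf fibration in the cohomological sense, namely $\bar\nu$ restricts nontrivially to the Dolbeault cohomology of each fibre, we have $h^{0,1}\neq0$.
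\end{ex}

\begin{ex}\label{ex3}
Consider a nilmanifold with invariant $(1,0)$-forms satisfying
\[d\nu_1=d\nu_2=0,\qquad d\nu_3=\nu_1\wedge\nu_2+\nu_1\wedge\bar\nu_1+\tfrac12\nu_2\wedge\bar\nu_2,\]
cf.~\cite{FPS}. Then $\pa\pb(\nu_3\wedge\bar\nu_3)=0$, so $i\sum_j\nu_j\wedge\bar\nu_j$ is pluriclosed. The two-form $\nu_1\wedge\nu_2=\pa\nu_3$ is holomorphic, so $k=1$ and $b_1=2h^{0,1}$ by Lemma~\ref{lem:N}. Hence $h^{1,0}_A$ cannot be replaced by $h^{0,1}$ in Theorem~A.
\end{ex}

\section{An index formula}
\label{sec:index}

Let $\omega$ be a pluriclosed metric. We attach two integers to it. We set $\epsilon:=1$ if $\omega$ is Hermitian-symplectic and $\epsilon:=0$ otherwise, and we let $r$ be the rank of the map
\begin{equation}\label{rmap}
H^{1,0}\to H^{3,1},\qquad\nu\mapsto[\pa\omega\wedge\nu].
\end{equation}
If $\epsilon=1$, then $r=0$, because $\pa\omega\wedge\nu=-\pb(\beta\wedge\nu)$. Consider the operator
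\[P:\Omega^{1,0}\oplus\Omega^{3,0}\to\Omega^{3,3}\oplus\Omega^{3,1},\qquad
P(\nu,\Theta):=\big(\pb\nu\wedge\omega^2,\ \pa(\omega\wedge\nu)+\pb\Theta\big).\]

\begin{prop}\label{prop:P}
The operator $P$ is elliptic of index $-\chi(\OO_X)$, and
\[\dim\ker P=h^{3,0}+h^{1,0}-r,\qquad\dim\operatorname{coker}P=h^{2,0}+\epsilon.\]
\end{prop}
\begin{proof}
Identify $\Lambda^{0,0}$ with $\Lambda^{3,3}$ and $\Lambda^{2,0}$ with $\Lambda^{3,1}$ by multiplication with $\omega^3$ and $\omega$, respectively. The K\"ahler identities hold for any metric up to terms of order zero. Hence, up to such terms,
\[P(\nu,\Theta)=(-\tfrac i3\pa^*\nu,\ \pa\nu-i\pa^*\Theta).\]
After rescaling $\Theta$ and the first component, this is $\pa+\pa^*:\Omega^{\mathrm{odd},0}\to\Omega^{\mathrm{even},0}$, which is elliptic of index $-\chi(\OO_X)$.

Let $P(\nu,\Theta)=0$. Then $\pb\nu$ is primitive, and the right-hand side of \eqref{basic} vanishes by Stokes' theorem. Therefore $\|\pa\nu\|^2+\|\pb\nu\|^2=0$. The kernel thus consists of the pairs with $\nu\in H^{1,0}$ and $\pa\omega\wedge\nu+\pb\Theta=0$, and it has the stated dimension.

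To find the cokernel, we pair $(\mu,\rho)\in\Omega^{3,3}\oplus\Omega^{3,1}$ with $(f,\sigma)\in\Omega^{0,0}\oplus\Omega^{2,0}$ by $\int(\bar f\mu+\bar\sigma\wedge\rho)$. Integration by parts shows that $(f,\sigma)$ annihilates the image of $P$ if and only if
\begin{equation}\label{coker}
\pa\sigma=0,\qquad\pa(f\omega^2)+\pb\sigma\wedge\omega=0.
\end{equation}
Assume \eqref{coker}, and put
\[\phi:=2f\pa\omega+\pb\sigma,\qquad\psi:=\phi+\pa f\wedge\omega.\]
The second equation says that $\psi$ is primitive. Hence $\omega\wedge\bar\phi=-\pb\bar f\wedge\omega^2$, and
\begin{equation}\label{psi}
\psi\wedge\bar\psi=\psi\wedge\bar\phi=\phi\wedge\bar\phi-\pa f\wedge\pb\bar f\wedge\omega^2.
\end{equation}
We integrate the four terms of $\phi\wedge\bar\phi$ separately. First, $\int\pb\sigma\wedge\pa\bar\sigma=\int d\sigma\wedge d\bar\sigma=0$. Next, $\pa\pb\omega=0$ implies $\pa\pb\omega^2=2\pa\omega\wedge\pb\omega$, so that
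\[\int4|f|^2\pa\omega\wedge\pb\omega=2\int\pa\pb|f|^2\wedge\omega^2.\]
Finally, Stokes' theorem and the conjugate of \eqref{coker} give
\[\int f\pa\omega\wedge\pa\bar\sigma=-\int\pa f\wedge\omega\wedge\pa\bar\sigma=\int\pa f\wedge\pb(\bar f\omega^2)=-\int\bar f\,\pa\pb f\wedge\omega^2,\]
and by conjugation $\int\bar f\,\pb\sigma\wedge\pb\omega=-\int f\,\pa\pb\bar f\wedge\omega^2$. In the sum the second derivatives of $f$ cancel, leaving
\[\int\phi\wedge\bar\phi=2\int(\pa f\wedge\pb\bar f+\pa\bar f\wedge\pb f)\wedge\omega^2.\]
Together with \eqref{psi} and \eqref{HR}, this yields
\[-\|\psi\|^2=\int(i\pa f\wedge\pb\bar f+2i\pa\bar f\wedge\pb f)\wedge\omega^2\geq0.\]
Consequently $f$ is constant and $2f\pa\omega+\pb\sigma=0$. Conversely, these two conditions and $\pa\sigma=0$ imply \eqref{coker}. The solutions with $f=0$ are the holomorphic two-forms, by Lemma~\ref{lem:N}(i). A solution with $f\neq0$ exists if and only if $\omega$ is Hermitian-symplectic.
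\end{proof}

\begin{thm}\label{thm:index}
For every pluriclosed metric $\omega$ on $X$,
\begin{equation}\label{RR}
\chi(\OO_X)=\epsilon-(h^{1,0}-r)+h^{2,0}-h^{3,0}.
\end{equation}
If $N=0$, then $\omega-D\alpha$ is closed for some $\alpha\in\Omega^{1,0}$.
\end{thm}
\begin{proof}
Formula \eqref{RR} restates Proposition~\ref{prop:P}. Let $B\subset H^{0,2}$ be the image of $\overline{H^{2,0}}$, which has dimension $h^{2,0}-k$. For $\sigma\in H^{2,0}$ and $\nu\in H^{1,0}$ we have
\[\int\bar\sigma\wedge\pa\omega\wedge\nu=\int\pa(\bar\sigma\wedge\omega\wedge\nu)=0.\]
So $B$ is orthogonal to the image of \eqref{rmap} under Serre duality, and therefore
\[e:=h^{0,2}-\dim B-r\geq0.\]
On the other hand, $\chi(\OO_X)=1-h^{0,1}+h^{0,2}-h^{3,0}$. Comparing with \eqref{RR} and using Lemma~\ref{lem:N}(iii), we find
\[\dim N+\epsilon=1+e.\]
If $N=0$, this forces $\epsilon=1$ and $e=0$. Then $r=0$, so $B=H^{0,2}$. Let $\Omega=\omega+\beta+\bar\beta$ be closed. Since $\bar\beta$ is $\pb$-closed, we can write $\beta=\sigma+\pa\alpha$ with $\sigma\in H^{2,0}$. The form $\Omega-\sigma-\bar\sigma-d(\alpha+\bar\alpha)=\omega-D\alpha$ is then closed.
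\end{proof}

\section{A positivity theorem}
\label{sec:pos}

In this section we fix a pluriclosed metric $\omega_0$, a form $\nu\in\Omega^{1,0}$ and $\lambda\in\{-1,0,1\}$. We write
\[v:=\lambda\omega_0+D\nu,\qquad\theta_t:=\omega_0+tD\nu,\qquad I:=\{t\geq0\mid\lambda t\le1\}.\]

\begin{thm}\label{thm:pos}
Assume that $\deg_\omega v\geq\lambda$ for all $\omega\in\A(\omega_0)$. Then $\theta_t$ is big for all $t\in I$.
\end{thm}

The hypothesis implies that Monge--Amp\`ere volumes increase with $t$, as long as $\theta_t$ can be made positive by adding a $\pa\pb$-exact form. This may cease to be possible along a subvariety. We will therefore replace the constant $t$ by a function which is small near that subvariety.

We assume the hypothesis of the theorem for the rest of the section. Let $b\in I$ be positive, with $\theta_b$ big. Theorem~\ref{thm:known}(iii) provides $u$, $Z$ and $\delta\in(0,1]$ such that $\theta_b+b\,\ddb u\geq\delta\omega_0$ on $X\setminus Z$. By convexity,
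\begin{equation}\label{conv}
\omega_0+x(D\nu+\ddb u)\geq\delta\omega_0\quad\text{on }X\setminus Z,\qquad0\le x\le b.
\end{equation}
Choose $s_0\in(0,\frac12]$ and $\eta>0$ with
\[s_0D\nu\geq-\tfrac\delta4\omega_0,\qquad\eta\,i\nu\wedge\bar\nu\le\tfrac\delta4\omega_0.\]
A \emph{profile} is a smooth function $g:\R\to[0,b]$ with $0\le g'\le\eta$ which is constant near $-\infty$. It defines a smooth form on $X$,
\[\theta_g:=\omega_0+D(g(u)\nu)=\omega_0+gD\nu+g'Q,\qquad Q:=\pb u\wedge\nu+\pa u\wedge\bar\nu,\]
where $g$ and $g'$ are evaluated at $u$. For all $x,y\in\R$, the positivity of $i\zeta\wedge\bar\zeta$ with $\zeta=x\pa u+iy\nu$ reads
\begin{equation}\label{square}
x^2\,i\pa u\wedge\pb u+xyQ+y^2\,i\nu\wedge\bar\nu\geq0.
\end{equation}

\begin{lem}\label{lem:profile}
Let $g$ be a profile, and let $G:\R\to\R$ be smooth with
\[0\le G'\le g\le G'+s_0,\qquad(g')^2\le\eta G''.\]
Then $\theta_g+\ddb G(u)\geq\frac\delta2\omega_0$ on $X\setminus Z$. If $G$ is constant near $-\infty$, this holds on $X$.
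\end{lem}
\begin{proof}
The form in question is
\[\big(\omega_0+G'(D\nu+\ddb u)\big)+(g-G')D\nu+\big(G''\,i\pa u\wedge\pb u+g'Q\big).\]
The first term is at least $\delta\omega_0$ by \eqref{conv}, and the second is at least $-\frac\delta4\omega_0$. The third vanishes where $G''=0$. Elsewhere it is at least $-\frac{(g')^2}{G''}i\nu\wedge\bar\nu\geq-\frac\delta4\omega_0$ by \eqref{square}. The last claim follows by continuity.
\end{proof}

The next lemma raises a profile by a definite amount without losing volume.

\begin{lem}\label{lem:up}
Let $g$ be a profile with $g(-\infty)=0$, let $s\in(0,s_0]$, and suppose that $\tilde g:=(1-\lambda s)g+s$ is a profile. For every metric $\omega=\theta_g+\ddb\varphi$ there is a metric $\tilde\omega=\theta_{\tilde g}+\ddb\tilde\varphi$ with $\tilde\omega^3\geq\omega^3$ on $X$.
\end{lem}
\begin{proof}
For $x\in[0,s]$, the function $g_x:=(1-\lambda x)g+x$ is a profile, being a convex combination of $g$ and $\tilde g$. We have
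\[\theta_{g_x}=\theta_g+x(v-\lambda\theta_g),\qquad v-\lambda\theta_{g_x}=(1-\lambda x)(v-\lambda\theta_g).\]
By Lemma~\ref{lem:profile} with $G'=g_x-x$, the form $\theta_{g_x}$ differs from a metric by a $\pa\pb$-exact form. Theorem~\ref{thm:known}(i) thus gives metrics $\omega_x=\theta_{g_x}+\ddb\varphi_x\in\A(\omega_0)$ with $\omega_x^3=e^{c(x)}\omega^3$, and $c(0)=0$ by uniqueness. They depend smoothly on $x$ by the implicit function theorem. Differentiating,
\[3(v-\lambda\theta_g+\ddb\dot\varphi_x)\wedge\omega_x^2=c'(x)\,\omega_x^3.\]
We multiply by the Gauduchon factor of $\omega_x$ and integrate, obtaining
\[c'(x)=3\deg_{\omega_x}(v-\lambda\theta_g)=\frac3{1-\lambda x}(\deg_{\omega_x}v-\lambda)\geq0.\]
So $\tilde\omega:=\omega_s$ has the required property.
\end{proof}

In order to repeat this step, we have to bring the value at $-\infty$ back to zero.

\begin{lem}\label{lem:reset}
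Let $g$ be a profile with $s:=g(-\infty)\in(0,s_0]$, and let $\omega=\theta_g+\ddb\varphi$ be a metric. For all $L>0$ and $\eps\in(0,\frac12)$ there are a profile $\hat g$ and a metric $\hat\omega=\theta_{\hat g}+\ddb\hat\varphi$ such that
\[\hat g(-\infty)=0,\qquad\hat g=g\text{ on }[-L,\infty),\qquad\hat g'\le\max(\sup g',\eps\eta),\]
and $\hat\omega\geq(1-2\eps)\omega$ on $\{u\geq-L\}$.
\end{lem}
\begin{proof}
Choose $L_1\geq L$ with $g=s$ on $(-\infty,-L_1]$, and a primitive $G$ of $g$. On $X\setminus Z$ put
\[\varphi_1:=(1-2\eps)\varphi+2\eps G(u),\qquad\varphi_2:=\eps su-M,\]
with a constant $M$. Lemma~\ref{lem:profile} shows that $\theta_g+\ddb\varphi_1\geq(1-2\eps)\omega$. Applied to the constant profile $s$, it also shows that $\theta_g+\ddb\varphi_2>0$ on $\{-\infty<u<-L_1\}$.

Take $M$ so large that $\varphi_2<\varphi_1-1$ on the compact set $\{-L_1-1\le u\le-L_1\}$. On $\{-\infty<u\le-L_1\}$ the function $\varphi_1-\varphi_2-\eps su$ is bounded. So there is $L_2>L_1+1$ with $\varphi_2>\varphi_1+1$ on $\{-\infty<u\le-L_2\}$.

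Let $h$ be a profile with $h(-\infty)=0$, $h=s$ on $[-L_2-1,\infty)$ and $h'\le\eps\eta$. Let $H$ be its primitive with $H(x)=sx$ for $x\geq-L_2-1$. We define $\hat g:=g-s+h$ and
\[\hat\varphi:=\begin{cases}
\varphi_1&\text{on }\{u>-L_1-1\},\\
\widetilde\max(\varphi_1,\varphi_2)&\text{on }\{-L_2-1<u<-L_1\},\\
\eps H(u)-M&\text{on }\{u<-L_2\}.
\end{cases}\]
Here $\widetilde\max$ is a regularized maximum, equal to the maximum when its arguments differ by at least $1$. The definitions agree on the overlaps, and $\hat\varphi$ is smooth on $X$.

On the first two sets $\theta_{\hat g}=\theta_g$, so $\hat\omega:=\theta_{\hat g}+\ddb\hat\varphi$ is positive there. On the third set $\theta_{\hat g}=\theta_h$, and positivity follows from Lemma~\ref{lem:profile} applied to $h$ and $\eps H$. Finally, $g'$ and $h'$ have disjoint supports, which gives the bound on $\hat g'$.
\end{proof}

\begin{prop}\label{prop:unif}
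Let $A\geq0$ satisfy $D\nu\le A\omega_0$. For all $t\in(0,b)$ and all Gauduchon forms $S$,
\[\int\theta_t\wedge S\geq\frac{v_-}{4(4+2Ab)^3v_+}\int\omega_0\wedge S.\]
\end{prop}
\begin{proof}
Normalize $S$ by $\int\omega_0\wedge S=1$. Since $\lambda t<1$, there are $p\in\mathbb N$ and $s\in(0,s_0]$ such that the increasing sequence
\[t_0:=0,\qquad t_{j+1}:=(1-\lambda s)t_j+s\]
satisfies $t_p=t$. Fix $\eps\in(0,2^{-p})$ with $(1-2\eps)^{3p}\geq\frac14$, and let $L>0$.

By Theorem~\ref{thm:known}(i) and (iv), there is a metric $\omega_0+\ddb\varphi_0$ whose cube is at least $v_-\,\omega_0\wedge S$. Starting from this metric and the zero profile, we apply Lemma~\ref{lem:up} followed by Lemma~\ref{lem:reset}, and we do so $p$ times. In the $j$-th round the functions involved take values in $[0,t_j]$, equal $t_j$ on $[-L,\infty)$, and have derivative at most $2^j\eps\eta\le\eta$. They are therefore profiles. We end up with a profile $g$ and a metric $\omega=\theta_g+\ddb\varphi$ such that
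\begin{equation}\label{lower}
g(-\infty)=0,\qquad g=t\text{ on }[-L,\infty),\qquad\omega^3\geq\tfrac14v_-\,\omega_0\wedge S\text{ on }\{u\geq-L\}.
\end{equation}

Next we bound $\int\omega^2\wedge\omega_0$. Let $G$ be a primitive of $g$, so that $G(u)$ is smooth on $X$. By \eqref{conv} and \eqref{square},
\begin{align*}
\theta_g-\ddb G(u)&=\omega_0+gD\nu-g\,\ddb u+g'(Q-i\pa u\wedge\pb u)\\
&\le2(\omega_0+gD\nu)+\eta\,i\nu\wedge\bar\nu\le(3+2Ab)\omega_0.
\end{align*}
Thus $\omega\le\omega':=(3+2Ab)\omega_0+\ddb(\varphi+G(u))$, and Theorem~\ref{thm:known}(iv) gives
\begin{equation}\label{upper}
\int3\omega^2\wedge\omega_0\le\int(\omega'+\omega_0)^3\le(4+2Ab)^3v_+.
\end{equation}

At every point $\omega_0\le(\operatorname{tr}_\omega\omega_0)\,\omega$, where $\operatorname{tr}_\omega\omega_0=3\omega^2\wedge\omega_0/\omega^3$. As an inequality between products of volume forms, this implies
\[(\omega\wedge S)\,(3\omega^2\wedge\omega_0)\geq\omega^3\,(\omega_0\wedge S).\]
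From the Cauchy--Schwarz inequality, \eqref{lower} and \eqref{upper} we deduce
\[\int\theta_g\wedge S=\int\omega\wedge S\geq\frac{v_-}{4(4+2Ab)^3v_+}\Big(\int_{\{u\geq-L\}}\omega_0\wedge S\Big)^2.\]
Now let $L\to\infty$. The last integral tends to $1$, since $Z$ has measure zero. The profile $g$ depends on $L$, but $g(u)-t$ is bounded by $b$ and supported in $\{u\le-L\}$. Hence
\[\int(\theta_g-\theta_t)\wedge S=2\Re\int(g(u)-t)\,\nu\wedge\pb S\longrightarrow0,\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
The set of $t\in I$ for which $\theta_t$ is big is an interval containing $0$, and it is open in $I$. Suppose that its supremum $b^*$ is finite. The constant in Proposition~\ref{prop:unif} does not depend on $u$ or $\delta$, and it stays bounded below as $b$ increases to $b^*$. Letting $t\to b^*$, we see that $\theta_{b^*}$ is big. The interval is thus also closed in $I$, so it equals $I$.
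\end{proof}

\section{The K\"ahler criterion and the non-K\"ahler threefolds}
\label{sec:main}

In this section $X$ carries a pluriclosed metric $\omega_0$. We treat the cases $N\neq0$ and $N=0$ in turn.

\begin{thm}\label{thm:current}
If $N\neq0$, there are a nonzero closed positive $(1,1)$-current $T$ and a $\pa$-exact holomorphic two-form $\sigma$ such that $T+\sigma+\bar\sigma$ is exact.
\end{thm}
\begin{proof}
Let $\nu$ represent a nonzero element of $N$. The closed form $a=\pb\nu$ is not $\pa\pb$-exact, and Lemma~\ref{lem:N}(ii) gives
\[q(\Re a,\Re a)+q(\Im a,\Im a)=q(a,\bar a)\geq0.\]
Since $q$ vanishes on $\pa\pb$-exact forms, at least one of $\Re a$ and $\Im a$ is not $\pa\pb$-exact and has nonnegative square. Replacing $\nu$ by $-i\nu$ if necessary, we may assume that this holds for $v:=D\nu=2\Re a$.

The form $q$ is the same for all $\omega\in\A(\omega_0)$. So \eqref{HI} shows that $\deg_\omega v$ never vanishes on this convex set. After a change of sign of $\nu$, it is positive throughout. Theorem~\ref{thm:pos} with $\lambda=0$ now says that $\omega_0+tv$ is big for all $t\geq0$. Dividing by $t$ and letting $t\to\infty$, we get $\int v\wedge S\geq0$ for all Gauduchon forms $S$.

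By Theorem~\ref{thm:known}(ii) there is a positive current $T=v+\ddb u$, which is closed. If $T$ were zero, then $u$ would be smooth by elliptic regularity and $v$ would be $\pa\pb$-exact. Finally, $\sigma:=\pa\nu$ is holomorphic and $T+\sigma+\bar\sigma=d(\nu+\bar\nu)+\ddb u$.
\end{proof}

\begin{cor}\label{cor:obs}
If $N\neq0$, then $X$ has no balanced metric and no Hermitian-symplectic metric. In particular, $X$ is not K\"ahler.
\end{cor}
\begin{proof}
The current $T$ pairs to zero with every closed $(2,2)$-form, so none of these is positive definite. This excludes balanced metrics. Suppose that $\Omega=\omega+\beta+\bar\beta$ is closed, with $\omega>0$. Subtracting from $\beta$ a multiple of the closed form $\sigma$, we can arrange that $\int\sigma\wedge\bar\beta\wedge\omega=0$. Then
\[0=\int(T+\sigma+\bar\sigma)\wedge\Omega^2=\int T\wedge(\omega^2+2\beta\wedge\bar\beta)>0,\]
a contradiction.
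\end{proof}

\begin{thm}\label{thm:crit}
For a compact connected pluriclosed threefold $X$, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $X$ is K\"ahler;
\item $N=0$;
\item $b_1=2h^{1,0}_A$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{lem:N}(iv) and Corollary~\ref{cor:obs}, it remains to show that (ii) implies (i). Theorem~\ref{thm:index} provides a closed form $\kappa=\omega_0-D\alpha_0$. Every $\omega\in\A(\omega_0)$ can be written as $\omega=\kappa+D\alpha$. It is then the $(1,1)$-part of the closed form $\kappa+d(\alpha+\bar\alpha)$, whose $(2,0)$-part is $\pa\alpha$. By \eqref{HS},
\begin{equation}\label{kappa}
q(\kappa,\kappa)=\int\kappa^3=\int\omega^3+6\|\pa\alpha\|^2\geq\int\omega^3.
\end{equation}
Hence $|\deg_\omega\kappa|\geq1$ by \eqref{HI}. Since $\A(\omega_0)$ is connected, there are two cases.
\begin{enumerate}[(1)]
\item $\deg_\omega\kappa\geq1$ for all $\omega\in\A(\omega_0)$. We apply Theorem~\ref{thm:pos} with $\lambda=1$ and $\nu=-\alpha_0$, so that $v=\kappa$. It follows that $\theta_1=\kappa$ is big, and $X$ is K\"ahler by Theorem~\ref{thm:known}(v).

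\item $\deg_\omega\kappa\le-1$ for all $\omega\in\A(\omega_0)$. We apply Theorem~\ref{thm:pos} with $\lambda=-1$ and $\nu=\alpha_0$, so that $v=-\kappa$. It follows that $\omega_0+t(\omega_0-\kappa)$ is big for all $t\geq0$. Thus $\int(\omega_0-\kappa)\wedge S\geq0$ for all Gauduchon forms $S$.

Put $\beta:=\pa\alpha_0$ and $\Omega:=\omega_0+\beta+\bar\beta$, which is closed and cohomologous to $\kappa$. For $S=(\Omega^2)^{2,2}$, equations \eqref{HS} and \eqref{kappa} give
\[0\le\int\omega_0\wedge S-\int\kappa\wedge\Omega^2=\Big(\int\omega_0^3+2\|\beta\|^2\Big)-\int\kappa^3=-4\|\beta\|^2.\]
So $\beta=0$, and $\omega_0=\Omega$ is itself a K\"ahler metric.\qedhere
\end{enumerate}
\end{proof}

We can now complete the description of the non-K\"ahler case.

\begin{thm}\label{thm:types}
A compact connected pluriclosed threefold which is not K\"ahler carries a current $T$ as in Theorem~\ref{thm:current}, and it belongs to exactly one of the types {\upshape(I)}, {\upshape(II)}, {\upshape(III)} of Theorem~B. Each type occurs.
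\end{thm}
\begin{proof}
By Theorem~\ref{thm:crit} we have $N\neq0$, so Theorem~\ref{thm:current} applies. Lemma~\ref{lem:N}(iii) gives $(h^{0,1}-h^{1,0})+k=1$, where both summands are nonnegative. The bounds on $b_1$ in the same lemma leave exactly the three possibilities listed. If $k=0$, then $\sigma=0$ and $T$ is exact. Examples~\ref{ex1}, \ref{ex2} and~\ref{ex3} have types (I), (II) and (III), respectively.
\end{proof}

\begin{cor}\label{cor:proj}
Let $X$ be a compact connected pluriclosed threefold.
\begin{enumerate}[\upshape(i)]
\item If $h^{0,1}=h^{2,0}=0$, then $X$ is projective.
\item If $X$ has no nonzero holomorphic forms of positive degree, then its Todd genus $c_1c_2/24$ is $0$ or $1$. It equals $1$ if and only if $X$ is projective.
\end{enumerate}
\end{cor}
\begin{proof}
By Kodaira's theorem, a compact K\"ahler manifold with $h^{2,0}=0$ is projective. In (i) we have $h^{1,0}_A=h^{0,1}+k=0$, so $X$ is K\"ahler by Theorem~\ref{thm:crit}. In (ii), the Riemann--Roch theorem and \eqref{RR} give $c_1c_2/24=\epsilon$. If $\epsilon=1$, then $N=0$ by Corollary~\ref{cor:obs}, and $X$ is K\"ahler. Conversely, if $X$ is projective, we may apply \eqref{RR} to a K\"ahler metric, which has $\epsilon=1$.
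\end{proof}

\section{Threefolds with vanishing first Chern class}
\label{sec:cy}

The first Bott--Chern class of $X$ vanishes if and only if the canonical bundle $K_X$ has a Hermitian metric with flat Chern connection. This holds in particular if $K_X$ is trivial.

\begin{thm}\label{thm:cy}
Let $X$ be a compact connected pluriclosed threefold with vanishing first Bott--Chern class and without nonzero holomorphic vector fields. Then $X$ is projective, $K_X$ is trivial, and $h^{1,0}=h^{2,0}=0$.
\end{thm}
\begin{proof}
Let $E:=K_X^{-1}$, with its flat unitary connection. Contraction identifies $T^{1,0}X$ with $\Lambda^{2,0}\otimes E$, so there are no nonzero holomorphic $E$-valued two-forms. Since $c_1=0$ in real cohomology, Riemann--Roch gives $\chi(E^{\pm1})=\chi(\OO_X)=0$.

Suppose that $E$ is not holomorphically trivial, and let $P_E$ be the operator $P$ acting on $E$-valued forms. By the symbol computation in Proposition~\ref{prop:P}, its index is $-\chi(E^{-1})=0$. Its kernel contains $(0,\Theta)$, where $\Theta$ is a nonzero holomorphic section of $K_X\otimes E=\OO_X$. So its cokernel is nonzero.

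The computation of the cokernel in Proposition~\ref{prop:P} uses only Stokes' theorem, the Leibniz rule and $d^2=0$. It therefore remains valid for the flat unitary bundle $E$. It shows that a nonzero element of the cokernel is a pair $(f,\sigma)$, where $f$ is a parallel section of $E$ and $2f\pa\omega+\pb\sigma=0$. As $E$ is nontrivial, $f=0$. Then $\sigma$ is a nonzero holomorphic $E$-valued two-form, which is impossible.

Thus $K_X$ is trivial, $h^{3,0}=1$ and $h^{2,0}=0$. Formula \eqref{RR} becomes
\[\epsilon=1+(h^{1,0}-r).\]
This forces $\epsilon=1$, hence $r=0$ and $h^{1,0}=0$. By Corollary~\ref{cor:obs} and Theorem~\ref{thm:crit}, $X$ is K\"ahler. It is projective because $h^{2,0}=0$.
\end{proof}

\begin{rem}
Let $X$ be pluriclosed and non-K\"ahler, with a nowhere vanishing holomorphic three-form $\Theta$. By Theorem~\ref{thm:cy} there is a holomorphic vector field $V\neq0$, and $\rho:=V\lrcorner\,\Theta$ is closed by Lemma~\ref{lem:N}(i). The positive measure $T\wedge\rho\wedge\bar\rho$ therefore has total mass zero. It follows that $V\lrcorner\,T=0$, so the closed current $T$ is invariant under the flow of $V$. In Example~\ref{ex3}, $V$ generates the fibres of an elliptic fibration, and $T$ can be taken to be the pull-back of a K\"ahler form from the base.
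\end{rem}

\end{document}
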